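\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newenvironment{pf}{\par\noindent{\em Proof:}\ }{\hfill$\square$\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cp}{\overline{\mathbb{CP}}{}^2}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{\mathrm{Gr}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Higher rank instantons, the Toda lattice \& basic classes]{On higher rank instantons, the Toda lattice \& basic classes}
\author{Claude}
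\date{Autonomous unpublished manuscript}

\begin{abstract}
Mari\~no and Moore predicted that the Donaldson invariants of rank $N$ bundles obey a blow-up formula given by hyperelliptic theta functions, and that they are finite sums over $(N-1)$-tuples of basic classes. We prove the blow-up formula for every $N$ and every smooth closed four-manifold with $b^+\geq 2$. We deduce that the invariants are supported at the $N$ maximally degenerate Seiberg-Witten curves. For simply connected manifolds we obtain a structure theorem in all ranks, with no simple type hypothesis. In the simple type case it is the Mari\~no-Moore formula up to the values of its finitely many coefficients.
\end{abstract}

\maketitle

\section*{Introduction}

Kronheimer \cite{K} extended Donaldson's invariants to bundles of any rank $N$, and Culler \cite{Cu} added the insertions coming from the higher Chern classes. Mari\~no and Moore \cite{MM} had already computed these invariants by physical methods. Their answer is governed by the curves of genus $N-1$
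\begin{equation}\label{curve}
 y+\frac{(-1)^N}{y}=P(x)=x^N+u_2x^{N-2}-u_3x^{N-3}+\dots+(-1)^Nu_N ,
\end{equation}
where the $u_r$ are the point classes. A blow-up should multiply the invariants by a theta function of this curve; see also \cite{LNS,EGM}. For $b^+\geq2$ only the $N$ rational curves of the family should contribute. Each contribution should be a finite sum of exponentials indexed by $(N-1)$-tuples of characteristic classes. Finally, the coefficients of this sum should be products of Seiberg-Witten invariants. Zentner \cite{Z} approached this conjecture through $PU(N)$ monopoles, and gave evidence that each step of an induction on the rank brings in one abelian monopole class.

For $N=2$ the blow-up formula is due to Fintushel and Stern \cite{FS1}, and the structure theorem to Kronheimer and Mrowka \cite{KM1}, with a second proof in \cite{FS2}. Manifolds not of simple type were treated by Mu\~noz \cite{Mu1,Mu2} and Wieczorek \cite{Wi}. In higher rank, Culler \cite{Cu} computed the restriction of the blow-up series to one of its variables, and the whole series for $N=3$. Daemi and Xie \cite{DX} computed the rank three invariants of elliptic surfaces without multiple fibres. Daemi, Iida and Scaduto \cite{DIS} proved the structure theorem for $N=3$, assuming simple type. For framed sheaves on the plane there is a blow-up formula in all ranks, due to Nakajima and Yoshioka \cite{NY}. To our knowledge, neither the full blow-up formula nor a structure theorem was known for smooth four-manifolds when $N\geq4$.

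\medskip

We prove both for all $N$. Let $X$ be a closed four-manifold with $b^+\geq2$, and let $D_{X,w}$ be its invariant for bundles with first Chern class $w$. Theorem \ref{blowup} states that
\begin{equation}\label{blowupformula}
 D_{X\#\cp,\,w-ne}\big(z\,e^{\pi(e,t)}\big)=D_{X,w}\big(z\,B_n(t)\big).
\end{equation}
Here $\pi(e,t)$ is the general linear combination of the $N-1$ classes attached to the exceptional sphere. The $B_n$ are explicit power series, and they are theta functions of the curve (\ref{curve}). Theorem \ref{spheres} gives a similar relation for every embedded sphere of negative square. Theorem \ref{points} shows that the point classes have joint eigenvalues only at the $N$ points where $P$ is a rescaled Chebyshev polynomial.

The invariant is therefore determined by its component $\DD_{X,w}$ at one of these points. If $X$ is simply connected and of simple type, Theorem \ref{structure} states that for $h_1,\dots,h_{N-1}\in H_2(X)$
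\begin{equation}\label{main}
 \DD_{X,w}\big(e^{\mu(h)}\big)=e^{\frac12\sum_l l\,h_l^2}\sum_{\mathbf K}c_{\mathbf K}\prod_{j=1}^{N-1}e^{\frac{\pi\ii j}{N}(K-K_j)\cdot w}\,\exp\Big(\sum_{l=1}^{N-1}\sin\frac{\pi jl}{N}\;K_j\cdot h_l\Big).
\end{equation}
The sum is over finitely many tuples $\mathbf K=(K_1,\dots,K_{N-1})$ of characteristic classes, and the numbers $c_{\mathbf K}$ do not depend on $w$. The class $K$ only fixes orientations. Without simple type the formula holds with polynomial coefficients, which may depend on $w$. We do not prove the last of the predictions above, which expresses the $c_{\mathbf K}$ through Seiberg-Witten invariants.

\medskip

The passage from embedded spheres to basic classes follows the plan of \cite{FS2}. The difficulty in higher rank is to obtain the relations for a sphere of square $-p$, since every flat connection on the surrounding lens space $L$ is reducible. We avoid gluing along $L$. As in \cite{Mu1}, we blow up $X$ until it contains a surface $\Sigma$ of square zero, and we then cut along $(S^1\times\Sigma)\#L$, where all flat connections are irreducible. A count of critical points, in the spirit of \cite{Fu}, shows that the Floer homology of this manifold is at most $p^{N-1}$ times as large as that of $S^1\times\Sigma$. This bounds the rank of a matrix built from products of $p$ blow-up series, and the leading terms of the series show that the bound is attained. For $p=2$ the rank condition determines the series, and theta functions satisfy it by Riemann's addition formula. A formal argument for the appearance of theta functions in such theories was given in \cite{Cu}.

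\medskip

The first section recalls the invariants and proves the blow-up formula in the degrees where no bubbling occurs. The second is algebraic: it characterises the series $B_n$, constructs them, and computes them on the nodal curve. The third contains the Floer theoretic argument, and the fourth the structure theorem. The last section compares the result with the full conjecture.

\section{Preliminaries, $U(N)$ invariants and Floer homology}

Throughout, $N\geq2$, and $X$ is a smooth closed connected oriented four-manifold with $b^+\geq2$. We identify $H_2$ with $H^2$ and use complex coefficients unless others are named. The \emph{degree} of a class is half of its cohomological degree. We write $\ii=\sqrt{-1}$ and $\omega=e^{\pi\ii/N}$.

\subsection{The invariants}\label{invariants}

We use the invariants of \cite{K,Cu}, as presented in \cite[Section 2.1]{DX}. The universal $PU(N)$ bundle has rational Chern classes $c_2,\dots,c_N$, with formal Chern roots $x_1,\dots,x_N$ of sum zero. Let $\A(X)$ be the free graded-commutative algebra on the slant products of the $c_r$ with $H_0(X)$, $H_1(X)$ and $H_2(X)$. The point classes $u_r=c_r/\mathrm{pt}$ generate the ring
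\[
 R=\C[u_2,\dots,u_N].
\]
We write $P(x)=\prod_i(x-a_i)$, and $\C[a]$ for the polynomial ring in the $a_i$ modulo $\sum a_i$. For $\alpha\in H_2(X)$ we replace the generators $c_r/\alpha$ by
\[
 \pi_j(\alpha)=\frac1{j+1}\Big(\sum_ix_i^{j+1}\Big)\Big/\alpha\quad(1\leq j\leq N-1),\qquad \pi(\alpha,t)=\sum_jt_j\pi_j(\alpha).
\]
This change is triangular over $R$, and $\pi_j(\alpha)$ has degree $j$.

For $w\in H^2(X;\Z)$ the invariant is a linear map $D_{X,w}:\A(X)\to\C$. It vanishes except in degrees congruent modulo $2N$ to
\[
 d_w=-(N-1)w^2-\tfrac12(N^2-1)(1-b_1+b^+).
\]
Suppose that $w$ is \emph{coprime} to $N$, meaning that its value on some integral class is. Then $D_{X,w}(z)$ counts the points of a perturbed moduli space cut down by generic cycles, one for each factor of $z$. Each cycle depends on the connection only near a point, a loop or a surface. A bubble lowers the real dimension by $4N$, and it releases the conditions of at most one point, one loop or two surfaces. Hence the lower strata of the Uhlenbeck closure of a cut-down moduli space have codimension at least $4$.

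We fix a homology orientation and a characteristic class $K\in H^2(X;\Z)$, and multiply the standard orientation of \cite{K} by
\begin{equation}\label{sign}
 (-1)^{(N-1)(w^2+K\cdot w)/2}.
\end{equation}
Then $D_{X,w}$ depends only on $w$ modulo $N$. On a K\"ahler surface with canonical class $K$ this is the complex orientation; see \cite{K} and \cite[Section 2.9]{KM2}.

On $\hat X=X\#\cp$, with exceptional class $e$, we use the characteristic class $K+e$. Note that $(w-ne)\cdot e=n$. If $w$ is not coprime to $N$, then $D_{X,w}(z)$ is by definition $D_{\hat X,w-e}(z\,\pi_1(e)^{N-1})$.

\subsection{Floer homology}

A $U(N)$ bundle over a closed connected oriented three-manifold $Y$ is \emph{admissible} if its first Chern class is coprime to $N$. We omit the bundle from the notation. We use the following two facts.

\begin{enumerate}
\item[(F1)] (\cite{KM2}, \cite[Section 3]{DX}) There is a finite-dimensional Floer homology $I(Y)$. Its chain complex is generated by the critical points of a non-degenerate holonomy perturbation of the Chern-Simons functional, modulo gauge transformations of determinant one. A cobordism $W$ with a bundle and an element of $\A(W)$ induces a linear map. These maps respect composition. If $X$ is cut along admissible three-manifolds, their composite is $D_{X,w}$.
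\item[(F2)] (\cite[Section 3.2]{DX}, \cite[Section 2]{DIS}) Let $Y=S^1\times\Sigma$ with $\Sigma$ of genus at least two, and let the bundle be pulled back from one on $\Sigma$ of degree coprime to $N$. The critical set consists of $N$ copies of the moduli space $\mathcal N$ of stable bundles with fixed determinant, and $V=I(Y)$ has dimension $N\dim H^*(\mathcal N)$. It is spanned by the relative invariants of $D^2\times\Sigma$, for all insertions and all extensions of the bundle. Its natural pairing is non-degenerate.
\end{enumerate}

Pairings of these relative invariants are invariants of $S^2\times\Sigma$ for metrics containing a long cylinder on $Y$. Such metrics have no reducible solutions of bounded energy.

\subsection{Algebraic preliminaries}\label{algebra}

Let $R[\partial]=R[\partial_1,\dots,\partial_{N-1}]$, with $\deg\partial_j=j$. It acts on power series by $\partial_j=\partial/\partial t_j$. For $f\in R[\partial]$, $\alpha\in H_2(X)$ and $\lambda\in\Z^N$ with mean $\bar\lambda$, we define $f[\alpha]\in\A(X)$ and $f(\lambda)\in\C[a]$ by the substitutions
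\[
 \partial_j\mapsto\pi_j(\alpha)\qquad\text{and}\qquad\partial_j\mapsto\sum_i(\lambda_i-\bar\lambda)a_i^j .
\]
On a family of connections whose restriction to a sphere $\sigma$ has the constant splitting type $\bigoplus\mathcal O(\lambda_i)$, the class $f[\sigma]$ is the characteristic class $f(\lambda)$.

For $0\leq n\leq N$ let $\Gr_n$ be the Grassmannian of $n$-dimensional quotients of $\C^N$. Write $1_S\in\Z^N$ for the indicator of a subset $S$, and let $\J_n$ be the ideal of all $f$ with $f(1_S)=0$ for $|S|=n$. Then $R[\partial]/\J_n$ is the equivariant cohomology of $\Gr_n$. It is free over $R$, with a homogeneous basis of $\binom Nn$ elements of degree at most $n(N-n)$. By the standard presentation of this ring, $\J_n$ is generated in degrees at most $N$. The integral
\[
 \int_nf=\sum_{|S|=n}\frac{f(1_S)}{\prod_{i\in S,\,j\notin S}(a_i-a_j)}\ \in R
\]
defines a perfect pairing on $R[\partial]/\J_n$. We put
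\[
 B_n^{\cl}(t)=\int_n\exp\Big(\sum_jt_j\partial_j\Big)\quad(0\leq n\leq N),\qquad B^{\cl}_n=0\quad\text{for all other }n\in\Z .
\]
In particular $B_0^\cl=B_N^\cl=1$.

\subsection{The blow-up formula in low degrees}

Give $\cp$ the Fubini-Study metric. Let $A_n$ be the sum of $n$ abelian instantons of degree one on $e$ and of $N-n$ trivial ones.

\begin{lemma}\label{minimal}
Let $F\to\cp$ be a Hermitian bundle with an anti-self-dual connection. Then the integer $k(F)=-\mathrm{ch}_2(F)-\frac12c_1(F)\cdot e$ is non-negative. If it is zero, the connection is a sum of abelian instantons of degree $0$ or $1$.
\end{lemma}

\begin{pf}
The number $-k(F)$ is the index of a $Spin^c$ Dirac operator coupled to $F$. The scalar curvature is positive, so the Weitzenb\"ock formula shows that this operator has no kernel. This proves the first claim.

For the second we may suppose that $F$ is irreducible, of rank $r$ and degree $d$, because $k$ is additive. All instantons on $\cp$ are regular \cite{AHS}. So the dimension $2d(r-d)+4rk(F)-(r^2-1)$ of the moduli space is non-negative. If $k(F)=0$ this gives $r^2-1\leq r^2/2$. Hence $r=1$, and $k(F)=\frac12d(d-1)$.
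\end{pf}

\begin{prop}\label{low}
Let $0\leq n\leq N$, and let $f\in R[\partial]$ have degree less than $n(N-n)+2N$. Then for all $z\in\A(X)$
\[
 D_{\hat X,w-ne}(z\,f[e])=D_{X,w}\Big(z\int_nf\Big).
\]
The same holds for $S^2\times\Sigma$ with the metrics and bundles of \emph{(F2)}.
\end{prop}

\begin{pf}
We may suppose that $f$ is homogeneous and $z$ is a monomial. We may also suppose that $w$ is coprime to $N$, since the general case follows by one more blow-up. Choose the perturbation and the cycles for $z$ away from the blow-up point, and let the neck of the connected sum shrink as in \cite[Section 7.2]{DK}. Let $\hat M$ be the Uhlenbeck closure of the moduli space over $\hat X$ cut down by $z$ alone. Its real dimension is $2\deg f$.

Consider a limit of points of $\hat M$. By Lemma \ref{minimal}, the instanton number left on $\cp$ and in the neck exceeds that of $A_n$ by an integer $k\geq0$. What remains on $X$ is an ideal connection in a cut-down space of dimension
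\[
 2\deg f-2n(N-n)-4Nk .
\]
This is negative unless $k=0$. So for a small neck all points of $\hat M$ are close to $A_n$ near $e$, and have no bubbles there. The universal bundle therefore extends over $\hat M\times e$. The left hand side of the formula is the value of $f[e]$ on the fundamental class of $\hat M$.

Expand $f$ in a basis of $R[\partial]/\J_n$, and move the coefficients from $R$ into $z$. This leaves three cases.

If $f\in\J_n$, both sides vanish. Indeed, the splitting type of $A_n$ on $e$ is rigid, so it is the splitting type at every point of $\hat M$, and $f[e]$ is zero on $\hat M$.

If $\deg f<n(N-n)$, then $\hat M$ is empty, and again both sides vanish.

If $\deg f=n(N-n)$, the cut-down space over $X$ is a finite set of regular irreducible points. Since $A_n$ is regular, the gluing is unobstructed, and $\hat M$ contains one copy of $\Gr_n$ for each point. On $\Gr_n\times e$ the universal bundle is $\mathcal Q(1)\oplus\mathcal S$, with $\mathcal Q$ and $\mathcal S$ the tautological quotient and subbundle. By excision, the sign of a copy is the sign of its point times a universal constant. On a K\"ahler surface the copy is the complex manifold of elementary modifications along $e$ of a pulled-back bundle, so the constant is $+1$.
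\end{pf}

\section{The blow-up series and the Toda lattice}

We first show that a rank condition determines all higher terms of the blow-up series from those in Proposition \ref{low}. We then construct the series that satisfy it.

\subsection{Periodic families}

Give $t_j$ the weight $j$. In a family of series $(B_n)_{n\in\Z}$, we say that the coefficient in $B_n$ of a monomial of weight $d$ has \emph{excess} $d-n(N-n)$. A coefficient of $B_n^\cl$ is homogeneous of degree equal to its excess.

\begin{definition}
Let $Z$ be a commutative $R$-algebra. A family $B_n\in Z[[t]]$ is called \emph{periodic} if $B_{n+N}=B_n$ for all $n$, and if for $0\leq n\leq N$ its coefficients of excess less than $2N$ are those of $B_n^\cl$.
\end{definition}

Let $n\notin[0,N]$ have residue $n_0\in[0,N)$. Then
\begin{equation}\label{shift}
 n_0(N-n_0)-n(N-n)\ \text{ is a positive multiple of }2N .
\end{equation}
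So the second condition of the definition holds for all $n$.

Let $\mathcal Z$ be the graded $R$-algebra freely generated by one symbol for each $n\in\Z$ and each coefficient of excess at least $2N$, with degree equal to the excess. The \emph{generic family} has these symbols as its coefficients, and agrees with $B^\cl$ in smaller excess. Every periodic family is a specialisation of it, and so is $B^\cl$.

For $p\geq1$ and $m\in\Z$ we attach an infinite matrix $M_{p,m}$ to any family. Take $p$ sets of variables $t^{(\nu)}$, with derivatives $\partial^{(\nu)}$. A row is a pair $(l,f)$, with $l\in\Z$ and $f\in R[\partial]$ homogeneous. A column is a pair $(k,g)$, where $k\in\Z^p$ has sum $m$ and $g$ is a homogeneous polynomial over $R$ in the differences $\partial_j^{(\nu)}-\partial_j^{(\nu+1)}$. The entry is
\begin{equation}\label{entry}
 \langle l,f\,|\,k,g\rangle=f\big(\partial^{(1)}+\dots+\partial^{(p)}\big)\;g\,\prod_{\nu=1}^pB_{k_\nu-l}\big(t^{(\nu)}\big)\Big|_{t^{(\nu)}=0}.
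\end{equation}
A \emph{core} is an invertible square submatrix of size $p^{N-1}$.

\begin{lemma}\label{invertible}
If a square submatrix is invertible for $B^\cl$, then it is invertible for the generic family, and hence for every periodic family.
\end{lemma}

\begin{pf}
The degree of a generic entry is the sum of a function of the row and a function of the column. So the determinant is homogeneous in $\mathcal Z$. The specialisation $\mathcal Z\to R$ to $B^\cl$ preserves degrees and takes the determinant to a unit. It therefore has degree zero, and is a non-zero complex number.
\end{pf}

\begin{prop}\label{cores}
For all $p$ and $m$ one can choose rows with $l=0$, and columns, which form a core of $M_{p,m}$ for every periodic family.
\end{prop}

\begin{pf}
Consider the decreasing vectors $\lambda\in\Z^N$ of sum $m$ with $\lambda_1-\lambda_N\leq p$. Let $\Gamma_\lambda\subset\Gamma'_\lambda\subset S_N$ be the stabilisers of $\lambda$ and of $\lambda\bmod p$. These $\lambda$ are the lattice points of an alcove of the affine Weyl group of level $p$. So they represent the $S_N$-orbits of the vectors in $(\Z/p)^N$ of sum $m$, and
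\begin{equation}\label{count}
 \sum_\lambda[S_N:\Gamma'_\lambda]=p^{N-1}.
\end{equation}

We first choose columns. For each $\lambda$ put $S_\nu^\lambda=\{i:\lambda_i\geq\lambda_N+\nu\}$ and $k_\nu=|S^\lambda_\nu|$. The sum of the $k_\nu$ differs from $m$ by a multiple of $N$. By periodicity we may add this multiple to $k_1$ and still compute with $k$ itself. For $B^\cl$ we have
\begin{equation}\label{localise}
 \langle0,f\,|\,k,g\rangle=\sum_{|S_\nu|=k_\nu}\frac{f(1_{S_1}+\dots+1_{S_p})\;g(1_{S_1},\dots,1_{S_p})}{\prod_\nu\prod_{i\in S_\nu,\,j\notin S_\nu}(a_i-a_j)} .
\end{equation}
Up to permutation and a constant vector, $\sum_\nu1_{S_\nu}$ is at most $\lambda$ in the dominance order. Equality holds exactly for nested sets. On the sets $S_\nu^\lambda$ the difference $\partial_j^{(\nu)}-\partial_j^{(\nu+1)}$ becomes, up to an element of $R$, the $j$-th power sum of the $a_i$ with $\lambda_i=\lambda_N+\nu$. For $0<\nu<p$ these power sums generate $\C[a]^{\Gamma'_\lambda}$ over $R$. We choose polynomials $g$ whose values form a homogeneous $R$-basis of this ring. There are $[S_N:\Gamma'_\lambda]$ of them.

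For the rows we use the stratification of the space of holomorphic structures over $S^2$ by splitting type. By \cite{AB} it is equivariantly perfect, and the equivariant cohomology of the whole space is generated by the tautological classes. The stratum of $\lambda$ has cohomology $\C[a]^{\Gamma_\lambda}$, and its normal bundle has Euler class $\pm\prod_{\lambda_i>\lambda_j}(a_i-a_j)^{\lambda_i-\lambda_j-1}$. Refine dominance to a total order of all splitting types. Perfection gives, for each $\psi\in\C[a]^{\Gamma_\lambda}$, an $f\in R[\partial]$ which vanishes on all earlier types and satisfies
\[
 f(\lambda)=\psi\prod_{\lambda_i>\lambda_j}(a_i-a_j)^{\lambda_i-\lambda_j-1}.
\]
By (\ref{localise}), this $f$ pairs to zero with the columns of all earlier $\lambda$. With a column of $\lambda$ it pairs to the equivariant integral of $\psi g$ over the flag manifold of type $\lambda$. That integral is a perfect pairing on $\C[a]^{\Gamma_\lambda}$, and $\C[a]^{\Gamma'_\lambda}$ is a direct summand. So we can choose elements $\psi$ dual to the chosen $g$.

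The resulting matrix for $B^\cl$ is unitriangular, and by (\ref{count}) it has size $p^{N-1}$. Now apply Lemma \ref{invertible}.
\end{pf}

We say that a periodic family \emph{satisfies} $(R_p)$ if each $M_{p,m}$ is a product of two matrices over $Z$ with inner size $p^{N-1}$. This is equivalent to the identity
\begin{equation}\label{factor}
 \langle\rho\,|\,\gamma\rangle=\sum_{i,j}\langle\rho\,|\,j\rangle\,(M^{-1})_{ji}\,\langle i\,|\,\gamma\rangle\qquad\text{for all rows $\rho$ and columns $\gamma$}
\end{equation}
for one core $M$, with rows $i$ and columns $j$. It then holds for every core.

\subsection{Uniqueness}

\begin{prop}\label{unique}
Over a given $R$-algebra $Z$, at most one periodic family satisfies $(R_2)$.
\end{prop}

\begin{pf}
For $p=2$ we label the rows by $n=k_1+k_2-2l$ and the columns by $d=k_1-k_2$. Then $n\equiv d\equiv m\pmod2$, and
\[
 \langle n,f\,|\,d,g\rangle=f(\partial+\partial')\,g(\partial-\partial')\,B_{\frac{n+d}2}(t)\,B_{\frac{n-d}2}(t')\Big|_{t=t'=0},\qquad f,g\in R[\partial].
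\]
Let $\mathfrak q\subset\mathcal Z$ be the ideal generated by the coefficients of the generic $B_b$ with $b<0$. Generic entries with $n<d$ lie in $\mathfrak q$.

Let $M$ be the submatrix with $0\leq n,d\leq N$, in which $f$ and $g$ run through bases of $R[\partial]/\J_n$ and $R[\partial]/\J_d$. Its size is $2^{N-1}$. For $B^\cl$ it is block triangular, and its diagonal blocks are the pairings $\int_nfg$. So $M$ is a core by Lemma \ref{invertible}.

Take $0\leq d<N$, any $f$, and $g\in\J_d$ with $\deg g<2N$. We claim that the right hand side of (\ref{factor}) for the generic entry $\langle d,f\,|\,d,g\rangle$ lies in $\mathfrak q$. Modulo $\mathfrak q$ both $M$ and $M^{-1}$ are block triangular. So a term
\[
 \langle d,f\,|\,d',g'\rangle\,(M^{-1})_{(d',g'),(n',f')}\,\langle n',f'\,|\,d,g\rangle
\]
lies in $\mathfrak q$ unless $d\geq d'\geq n'\geq d$. In that case the last factor has degree $\deg f'+\deg g-d(N-d)<2N$. It thus equals its value for $B^\cl$, which is $\int_df'g=0$. This proves the claim.

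Now let two periodic families satisfy $(R_2)$. Suppose that for $0\leq n\leq N$ they agree in excess less than $E$, where $E\geq2N$. By (\ref{shift}), their $B_b$ with $b\notin[0,N]$ agree in excess up to $E$. The generators of $\mathfrak q$ have positive degree, so the two specialisations agree on the part of $\mathfrak q$ of degree $E$. By the claim and (\ref{factor}), they agree on all the above entries $\langle d,f\,|\,d,g\rangle$ of degree $E$.

Let $\delta_n$ be the difference of the parts of excess $E$. It is a homogeneous polynomial of weight $E+n(N-n)$. Let $B^0_n$ be the part of excess zero, and let $\bar g\in\C[\partial]$ be the value of $g$ at $u=0$. Since $f$ is arbitrary, we have shown that
\[
 \bar g(\partial-\partial')\big(\delta_d(t)+B_d^0(t)\,\delta_0(t')\big)\Big|_{t'=t}=0 .
\]
Take $d=0$ and $g=\partial_i\partial_j$. This gives $\partial_i\partial_j\delta_0=0$. As $\delta_0$ has weight $E>N-1$, it vanishes, and so does $\delta_N$. For $0<d<N$ we now get $\bar g(\partial)\delta_d=0$ for the generators $g$ of $\J_d$. The ideal spanned by the $\bar g$ contains all monomials of degree greater than $d(N-d)$, so $\delta_d=0$. The proposition follows by induction on $E$.
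\end{pf}

\subsection{Construction of the series}

Put $q=(-1)^N$, and let $y=P-q/P-\dots\in R((x^{-1}))$ be the large solution of $y+q/y=P$. For $n\in\Z$ let
\[
 W_n=\operatorname{span}_R\{\,x^iy^j:\ 0\leq i<N,\ j\in\Z,\ i-Nj<N+n\,\}.
\]
Then $xW_n\subset W_{n+1}$ and $W_{n+N}=y^{-1}W_n$. For $0\leq n<N$ let $\psi_1,\psi_2,\dots$ be this basis in order of increasing degree in $x$:
\[
 y^{-1},\dots,x^{n-1}y^{-1},\quad1,\dots,x^{N-1},\quad y,\dots,x^{N-1}y,\quad y^2,\dots
\]
Put $\xi(x)=\sum_{j=1}^{N-1}t_jx^j$ and $\tr\xi=\sum_i\xi(a_i)$. Write $[x^r]$ for the coefficient of $x^r$.

\begin{definition}\label{defB}
For $0\leq n<N$ let
\[
 \tau_n(t)=\lim_{r\to\infty}\det\Big([x^{i-n-1}]\,e^{\xi}\psi_j\Big)_{1\leq i,j\leq r},\qquad B_n(t)=e^{-\frac nN\tr\xi}\,\tau_n(t)\in R[[t]].
\]
We extend $B_n$ to all $n\in\Z$ with period $N$.
\end{definition}

From now on $B_n$ denotes these series. By the Cauchy-Binet formula, the $r$-th determinant is a sum over partitions with at most $r$ parts. Each term is a Schur polynomial times a Pl\"ucker coordinate of $W_n$. So the limit exists coefficientwise, and $\tau_n$ is Sato's tau function of $W_n$; see \cite[Section 8]{SW}, where $t$ has the opposite sign. For other $n$ we let $\tau_n$ denote a tau function of $W_n$, defined up to a constant.

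\begin{prop}\label{model}
The family $B_n$ is periodic and satisfies $(R_2)$. It solves the Toda equation
\begin{equation}\label{toda}
 \partial_1^2\log B_n=-\frac{B_{n+1}B_{n-1}}{B_n^2}.
\end{equation}
At each $u\in\C^{N-1}$ where the curve \emph{(\ref{curve})} is smooth,
\begin{equation}\label{theta}
 B_n(t)=c_n\,e^{\mathsf Q(t)+\ell(t)+n\ell'(t)}\;\theta(Ut+\mathsf z_0+n\mathsf z_1).
\end{equation}
Here $\theta$ is the Riemann theta function of the curve, $\mathsf Q$ is quadratic, and $\ell,\ell',U$ are linear. The vector $\mathsf z_1$ is the Abel image of the difference of the two points at infinity, and $c_{n+1}c_{n-1}/c_n^2$ does not depend on $n$.
\end{prop}

\begin{pf}
Regard $q$ for a moment as a variable of degree $2N$. A coefficient of $B_n$, $0\leq n<N$, is then homogeneous in $R[q]$ of degree equal to its excess. In excess less than $2N$ we may therefore put $q=0$ and $y=P$. The $\psi_j$ with $j>n$ then form a monic basis of $R[x]$, so
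\begin{equation}\label{hankel}
 \tau_n|_{q=0}=(-1)^{n(n-1)/2}\det\Big([x^{-1}]\,\frac{x^{i+j}e^\xi}{P}\Big)_{0\leq i,j<n}=e^{\frac nN\tr\xi}B_n^\cl .
\end{equation}
The second equality follows from partial fractions and the Vandermonde determinant. Thus the family is periodic.

We need the leading terms on the $t_1$-axis. The degree of the Grassmannian gives
\begin{equation}\label{lead}
 B_n=t_1^{n(N-n)}\prod_{i=0}^{n-1}\frac{i!}{(N-n+i)!}+\dots\qquad(0\leq n\leq N).
\end{equation}
The coefficient of $t_1^{2N}$ in $B_0$ is a numerical multiple of $q$, so we may compute it at $u=0$. There $x^iy=x^{N+i}-qx^{i-N}+O(q^2)$, and no other basis element has negative powers of $x$ to first order in $q$. The element with $N+i=b$ contributes $-q(-1)^b$ times the Schur polynomial of the hook with leg length $b$ and size $2N$. Hence
\begin{equation}\label{lead0}
 B_0=1-q\sum_{b=N}^{2N-1}(-1)^b\binom{2N-1}b\frac{t_1^{2N}}{(2N)!}+\dots=1-\binom{2N-2}{N-1}\frac{t_1^{2N}}{(2N)!}+\dots
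\end{equation}

Now fix $u$ with smooth curve $C$. Let $\infty_+$ and $\infty_-$ be the pole and the zero of $y$. Then $W_n$ is the space of sections of $\mathcal O((N-1+n)\infty_-)$ over $C\setminus\infty_+$. We use two standard facts about tau functions. First, multiplying a subspace by $\exp\sum_{j>0}\eta_jx^{-j}$ multiplies its tau function by $\exp\sum j\eta_jt_j$ \cite[Section 3]{SW}. Second, the tau function of the sections of a line bundle on a smooth curve is a constant times $e^{\mathsf Q(t)+\ell(t)}\theta(Ut+\mathsf z_0)$, as a function of all the times $t_1,t_2,\dots$ Here $Ut$ is the class of the line bundle with transition function $e^\xi$ \cite[Section 9]{SW}.

The first fact, applied to $x^N/y$, shows that $\tau_{n+N}$ is proportional to $e^{\tr\xi}\tau_n$. So $B_n$ is proportional to $e^{-\frac nN\tr\xi}\tau_n$ for all $n$. The bundle $\mathcal O(\infty_-)$ is analytically trivial on $C\setminus\infty_+$, so after completion $W_n=\gamma^nW_0$ for a single function $\gamma$. On a circle around $\infty_+$ write $\gamma=x^{-1}e^{\eta_++\eta_-}$, splitting into positive and negative powers of $x$. Then $\tau_n(\xi)$ is proportional to $\tau_0(\xi+n\eta_+)$ times the exponential of $n$ times a linear form. The second fact now gives (\ref{theta}), with some constants $c_n\neq0$.

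By Fay's identity \cite[Chapter IIIb, \S1]{Mum}, the mixed derivative of $\log\theta(\mathsf z)$ along the tangents to $C$ at $\infty_+$ and $\infty_-$ is a linear combination of $1$ and $\theta(\mathsf z+\mathsf z_1)\theta(\mathsf z-\mathsf z_1)/\theta(\mathsf z)^2$. The hyperelliptic involution exchanges the two points, so both tangents point along $t_1$. Hence there are constants $c,c'$ with
\[
 \partial_1^2\log B_n=c'+\frac{c\,c_n^2}{c_{n+1}c_{n-1}}\,\frac{B_{n+1}B_{n-1}}{B_n^2}.
\]
Compare leading terms on the $t_1$-axis, using (\ref{lead}) and (\ref{lead0}). The case $n=0$ gives $c'=0$, and every $n$ gives $c\,c_n^2=-c_{n+1}c_{n-1}$. This proves (\ref{toda}) and the claim on the $c_n$.

It follows that in $B_{(n+d)/2}(t+t')B_{(n-d)/2}(t-t')$ the factor in front of the two theta functions is a function of $(n,t)$ times a function of $(d,t')$. Riemann's addition formula writes $\theta(\mathsf z+\mathsf z')\theta(\mathsf z-\mathsf z')$ as a sum of $2^{N-1}$ products of a function of $\mathsf z$ and a function of $\mathsf z'$. So $M_{2,m}$ has rank at most $2^{N-1}$ at $u$. Thus (\ref{factor}) holds on a dense set of points $u$, and hence over $R$.
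\end{pf}

\subsection{The nodal curve}

Put $x=\ii(v+v^{-1})$. Let $\m\subset R$ be the maximal ideal at which $P=\ii^N(v^N+v^{-N})$. We replace $t$ by the linear coordinates $s$ defined by
\begin{equation}\label{coords}
 \xi=\text{constant}-\ii\sum_{l=1}^{N-1}s_l\,(v^l+v^{-l}).
\end{equation}
Put
\[
 |s|^2=\sum_ll\,s_l^2,\qquad\phi_j(s)=\sum_l\sin\frac{\pi jl}N\;s_l .
\]
The functions $\phi_1,\dots,\phi_{N-1}$ are again linear coordinates. For $1\leq i<j<N$ and $\epsilon\in\{\pm1\}^{N-1}$ let
\[
 \beta_{ij}=\frac{\sin\frac{\pi(j+i)}{2N}}{\sin\frac{\pi(j-i)}{2N}},\qquad\beta_\epsilon=\prod_{i<j,\ \epsilon_i\neq\epsilon_j}\beta_{ij},\qquad\beta=\sum_\epsilon\beta_\epsilon .
\]
These positive constants are those of \cite{G}. A multisoliton formula like the following was predicted in \cite{EGM}.

\begin{prop}\label{nodal}
Let $\tilde B_n=e^{|s|^2/2}B_n$. Modulo $\m$,
\begin{equation}\label{soliton}
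 \tilde B_n=\ii^{(N-1)n}\sum_{\epsilon\in\{\pm1\}^{N-1}}\frac{\beta_\epsilon}\beta\,\exp\sum_j\epsilon_j\Big(\phi_j(s)+\frac{\pi\ii jn}N\Big).
\end{equation}
Over a quotient $\bar R$ of $R$ by any power of $\m$, the series $\tilde B_n$ is a finite sum of terms $b_{n,\epsilon}(s)\,e^{\sum\epsilon_j\phi_j(s)}$, with odd integers $\epsilon_j$ and polynomials $b_{n,\epsilon}\in\bar R[s]$.
\end{prop}

\begin{pf}
We first change the coordinate from $x$ to $v$. A tau function is a matrix coefficient $\langle n|e^{J(\xi)}|W_n\rangle$ in the fermionic Fock space, where $J(\xi)$ lifts multiplication by $\xi$ \cite{MJD}. The change of coordinate preserves the Fock space and the line spanned by $\langle n|$, and it changes $J$ by a linear functional. Split $\xi=\xi_-+\xi_0+\xi_+$ according to powers of $v$. Then $\langle n|J(\xi_-)=0$ and $[J(\xi_+),J(\xi_-)]=-|s|^2$. So $\tilde B_n$ is a unit times $e^{\ell_n(s)}\tau'_n(\xi_+)$. Here $\tau'_n$ is the tau function in the coordinate $v$, and $\ell_n$ is a linear form which is affine in $n$.

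Let $\Lambda=v^{1-N-n}\bar R[v]$. Suppose that a subspace of $\Lambda$ is the kernel of $r$ independent functionals $L_i$, each depending on finitely many jets. Then its tau function is a unit times
\begin{equation}\label{finitedet}
 \det\big(L_i(e^{-\xi_+}v^{b-N-n})\big)_{1\leq i,b\leq r}.
\end{equation}

Let first $\bar R=R/\m$. Then $y=\ii^Nv^N$, and all $f\in W_n$ lie in $\Lambda$ and satisfy $f(\omega^j)=f(\omega^{-j})$ for $0<j<N$. A count of degrees shows that these conditions define $W_n$. We have
\[
 -\xi_+(\omega^{\pm j})=\kappa_j\mp\phi_j,\qquad\kappa_j=\ii\sum_ls_l\cos\frac{\pi jl}N .
\]
By (\ref{finitedet}),
\[
 \tilde B_n=c_ne^{\ell_n+\sum_{0<j<N}\kappa_j}S_n,\qquad S_n=\det\Big(\sinh\big(\phi_j+\tfrac{\pi\ii j(n+b)}N\big)\Big)_{1\leq j,b<N},
\]
with new constants $c_n$. Expanding into Vandermonde determinants shows that the coefficient of $\exp\sum\epsilon_j(\phi_j+\pi\ii jn/N)$ in $S_n$ is a fixed constant times $\prod_{i<j}\sin\frac{\pi(j-\epsilon_i\epsilon_ji)}{2N}$. So $S_n/S_0(0)$ is the sum in (\ref{soliton}).

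By periodicity the linear exponent does not depend on $n$. It is zero, since neither $B_0$ nor the even function $S_0$ has linear terms. Letting $s_1\to+\infty$ in (\ref{toda}) gives $c_{n+1}c_{n-1}=c_n^2$. The last row of $S_1$ begins with
\[
 (-1)^j\phi_j=-\sum_ls_l\sin\frac{\pi j(N-l)}N ,
\]
and only $l=N-1$ contributes to the determinant. So the linear term of $S_1/S_0(0)$ is $(-1)^N\ii s_{N-1}=\ii^{1-N}t_{N-1}$. The linear term of $B_1$ is $t_{N-1}$. Hence $c_1/c_0=\ii^{N-1}$, which proves (\ref{soliton}).

Now let $\bar R$ be arbitrary, and put $\Delta=v^{2N}-1$. Hensel's lemma gives $y=\ii^Nv^N\eta$ with $\eta\in\bar R[v,\Delta^{-1}]$ and $\eta\equiv1$ modulo $\m$. The powers of $\eta$ have poles of bounded order. The space $W_n$ is a module over the ring $\mathcal O=\bar R+W_{-N}$, and both $W_n$ and $\mathcal O\Lambda$ lie in $\Delta^{-k}\Lambda$ for some $k$. The basis of $W_n$ stays independent modulo $\m$, so $\Delta^{-k}\Lambda/W_n$ is a free $\bar R$-module of finite rank.

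The element $y^2-q\in\mathcal O$ is congruent to $q\Delta$ modulo $\m$. It acts locally nilpotently on $\Lambda[\Delta^{-1}]/W_n$, because it does so modulo $\m$. So $W_n$ contains $\Lambda'=(y^2-q)^c\,\mathcal O\Lambda$ for some $c$. This is an $\mathcal O[v]$-module which contains $\Delta^{k'}\Lambda$ for large $k'$. The quotient $\Lambda[\Delta^{-1}]/\Lambda'$ is the sum of the generalised eigenspaces of $v$ at the roots of $\Delta$. The ring $\mathcal O$ separates the sets $\{\omega^j,\omega^{-j}\}$, $0\leq j\leq N$, so the $\mathcal O$-submodule $W_n/\Lambda'$ splits accordingly.

Thus $\Delta^kW_n\subset\Lambda$ is defined by jet conditions, each supported on one of these sets. Reduction modulo $\m$ shows that there are $2k+1$ conditions for each $0<j<N$, and $k$ for $j=0$ and for $j=N$. The factor $\Delta^k$ does not change the tau function, as $\deg\xi<2N$. In (\ref{finitedet}), a condition at $\omega^{\pm j}$ gives entries $e^{\kappa_j}(b_+e^{\phi_j}+b_-e^{-\phi_j})$ with polynomials $b_\pm$, and $\phi_0=\phi_N=0$. Since $\sum_{j\in\Z/2N}\kappa_j=0$, the linear exponent is the same as before up to a nilpotent term. That term contributes a polynomial. The second claim follows.
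\end{pf}

\section{Embedded spheres and the blow-up formula}

Let $Y=S^1\times\Sigma$ and $V=I(Y)$ be as in (F2). We prove the formulae first for operators on $V$, and then transfer them to closed manifolds.

\subsection{Connected sums with lens spaces}

\begin{prop}\label{bound}
Let $L$ be the boundary of the disc bundle of degree $-p$ over $S^2$, with any $U(N)$ bundle. Then
\[
 \dim I(Y\#L)\leq p^{N-1}\dim V .
\]
\end{prop}

\begin{pf}
The flat connections on $L$ with the given determinant are the conjugacy classes of representations $\rho:\Z/p\to U(N)$ with that determinant. Let $\Gamma_\rho$ be the centraliser. The total Betti number of the flag manifold $U(N)/\Gamma_\rho$ is the number of orderings of the eigenvalues of $\rho$. So these Betti numbers add up to $p^{N-1}$.

A critical point on $Y\#L$ consists of a critical point on each summand and a gluing parameter. Those on $Y$ are irreducible. So the critical set has one component for each $\rho$ and each of the $N$ copies of $\mathcal N$. This component is the $U(N)/\Gamma_\rho$-bundle over $\mathcal N$ associated with a universal vector bundle. By Leray-Hirsch and (F2), the critical set has total Betti number $p^{N-1}\dim V$.

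We have $H^1(L;\operatorname{ad}\rho)=0$, and the twisted $H^1$ of $Y$ is the tangent space of $\mathcal N$. The Mayer-Vietoris sequence then shows that the critical set is non-degenerate in the sense of Bott. The space $\mathcal N$ is simply connected and has torsion-free homology \cite{AB}, and its dimension is at least six. The same holds for each component, so by Smale's theorem \cite{Sm} the critical set has a perfect Morse function.

Holonomy perturbations approximate any smooth function on a compact manifold of irreducible connections \cite[Section 3]{KM2}. A small multiple of a good approximation has exactly $p^{N-1}\dim V$ critical points, all non-degenerate. They generate the Floer complex.
\end{pf}

\subsection{The blow-up operators}

Let $\mathbf B_n(t)\in\operatorname{End}(V)[[t]]$ be the map of the cobordism $([0,1]\times Y)\#\cp$ with the insertion $e^{\pi(e,t)}$. The bundle has degree $n$ on $e$, and we include the sign $(-1)^{(N-1)n(n-1)/2}$ from (\ref{sign}). Blow-up points and point insertions can be moved past each other. So the coefficients of the $\mathbf B_n$ and the point classes generate a commutative $R$-algebra $Z\subset\operatorname{End}(V)$.

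Let $W_p:Y\to Y\#L$ be the boundary connected sum of $[0,1]\times Y$ with the disc bundle of degree $-p$, and let $\sigma$ be the zero section. Fix a class $w$ on $W_p$ with $w\cdot\sigma=m$. Let
\[
 \Phi_{l,f}:V\to I(Y\#L)
\]
be the map for the class $w+l\sigma$ and the insertion $f[\sigma]$. We include the sign by which (\ref{sign}) changes from $w$ to $w+l\sigma$ when $K\cdot\sigma=-p$.

\begin{prop}\label{operators}
We have $\mathbf B_n=B_n$ on $V$. Moreover, let $M$ be the core of Proposition \ref{cores}, with rows $(0,f_i)$ and columns $j$. Then
\begin{equation}\label{Phi}
 \Phi_{l,f}=\sum_{i,j}\Phi_{0,f_i}\circ\langle l,f\,|\,j\rangle\,(M^{-1})_{ji}.
\end{equation}
\end{prop}

\begin{pf}
By (F2), the operators $\mathbf B_n$ are determined by invariants of $(S^2\times\Sigma)\#\cp$. These depend only on $n$ modulo $N$. With Proposition \ref{low}, this shows that $\mathbf B$ is a periodic family over $Z$. For the moment we form all matrices with this family.

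In $([0,1]\times Y)\#p\,\cp$ the class $\sigma=e_1+\dots+e_p$ is represented by an embedded sphere, and $K\cdot\sigma=-p$. So this cobordism is the composite of $W_p$ and a cobordism $W':Y\#L\to Y$. The differences $e_\nu-e_{\nu+1}$ are carried by $W'$. A column $(k,g)$ specifies a bundle and an insertion on $W'$, and so a map $\Psi_{k,g}:I(Y\#L)\to V$. We give it the sign (\ref{sign}) of the bundle with degrees $k_\nu$ on the $e_\nu$. Adding $l\sigma$ lowers these degrees by $l$. The composite cobordism is also a sequence of $p$ single blow-ups, so (F1) gives
\[
 \Psi_{k,g}\circ\Phi_{l,f}=\langle l,f\,|\,k,g\rangle .
\]

Consider the map $\Psi=(\Psi_j)_j:I(Y\#L)\to V^{\oplus p^{N-1}}$. It is surjective, because $M$ is invertible. By Proposition \ref{bound} it is bijective. The two sides of (\ref{Phi}) have the same composite with $\Psi$, so they are equal.

Composing (\ref{Phi}) with an arbitrary $\Psi_{k,g}$ gives (\ref{factor}). So $\mathbf B$ satisfies $(R_p)$ for all $p$. Propositions \ref{unique} and \ref{model} now show that $\mathbf B_n=B_n$.
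\end{pf}

\subsection{Closed four-manifolds}

Let $\sigma\subset X$ be an embedded sphere of negative square. We write $\A(\sigma^\perp)\subset\A(X)$ for the subalgebra in which all surface classes are orthogonal to $\sigma$.

\begin{lemma}\label{transfer}
Let $z\in\A(\sigma^\perp)$ be a monomial and $w\in H^2(X;\Z)$. There are a multiple blow-up $X'$ of $X$, a class $w'$, an element $z'$, and a connected surface $\Sigma\subset X'\setminus\sigma$ of genus at least two, with the following properties. We have $\Sigma^2=0$ and $w'\cdot\Sigma\equiv1\pmod N$. The element $z'$ is carried by the complement of $\sigma\cup\Sigma$. For all $l$ and $f$,
\[
 D_{X',w'+l\sigma}(z'f[\sigma])=D_{X,w+l\sigma}(z\,f[\sigma]).
\]
\end{lemma}

\begin{pf}
Choose $\alpha\in N\cdot H_2(X;\Z)$ orthogonal to $\sigma$, with $r=\alpha^2$ large. Blow up $r$ points away from $\sigma$. Let $\Sigma$ represent $\alpha+e_1+\dots+e_r$, and put $w'=w-e_1$. Replace the $i$-th surface factor $\pi_j(h)$ of $z$ by $\pi_j(h+(h\cdot\alpha)e_{i+2})$, and multiply the result by $\pi_{N-1}(e_1-e_2)$. This is $z'$. All its surface classes are orthogonal to $\sigma$ and $\Sigma$, so they can be represented in the complement.

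Each $e_i$ occurs at most linearly in $z'$. By Proposition \ref{low}, the only term that contributes is $z\,\pi_{N-1}(e_1)$, and $\int_1\partial_{N-1}=1$.
\end{pf}

\begin{theorem}[Blow-up formula]\label{blowup}
Let $X$ be a closed oriented four-manifold with $b^+\geq2$, and let $B_n$ be the series of Definition \ref{defB}. For all $w\in H^2(X;\Z)$, $n\in\Z$ and $z\in\A(X)$,
\[
 D_{X\#\cp,\,w-ne}\big(z\,e^{\pi(e,t)}\big)=D_{X,w}\big(z\,B_n(t)\big).
\]
\end{theorem}

\begin{pf}
Apply Lemma \ref{transfer} to $X\#\cp$ and $\sigma=e$. Its construction takes place in $X$, and it leaves the right hand side unchanged as well. We may thus suppose that $X$ contains a surface $\Sigma$ as in the lemma, disjoint from $z$. Move the blow-up point into a collar of the boundary $Y$ of a neighbourhood of $\Sigma$. The formula follows from (F1) and $\mathbf B_n=B_n$.
\end{pf}

For given $p$ and $m$, take the core $M$ of Proposition \ref{cores}, and define
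\begin{equation}\label{thetail}
 \theta_{i,l}(t)=\sum_{j=(k,g)}(M^{-1})_{ji}\;g\prod_{\nu=1}^pB_{k_\nu-l}\big(t^{(\nu)}\big)\Big|_{t^{(\nu)}=t}\ \in R[[t]].
\end{equation}
By (\ref{theta}), these are theta functions of order $p$.

\begin{theorem}[Sphere relations]\label{spheres}
Let $\sigma\subset X$ be an embedded sphere with $\sigma^2=-p<0$ and $w\cdot\sigma=m$. For all $l\in\Z$ and $z\in\A(\sigma^\perp)$,
\[
 D_{X,w+l\sigma}\big(z\,e^{\pi(\sigma,t)}\big)=(-1)^{(N-1)l(K\cdot\sigma+p)/2}\sum_{i=1}^{p^{N-1}}D_{X,w}\big(z\,f_i[\sigma]\,\theta_{i,l}(t)\big).
\]
\end{theorem}

\begin{pf}
By Lemma \ref{transfer} we may suppose that $X$ contains a surface $\Sigma$ as there. Join $\Sigma$ to $\sigma$ by an arc. Then $X$ is the union of $D^2\times\Sigma$, the cobordism $W_p$, and a remainder which carries $z$. Apply (F1) and (\ref{Phi}). The sign is the effect on (\ref{sign}) of replacing $-p$ by $K\cdot\sigma$.
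\end{pf}

\section{The structure of the invariants}

\subsection{The point classes}

For $\varrho^N=1$ let $P_\varrho$ be the polynomial with
\[
 P_\varrho(v-\varrho/v)=v^N+(-\varrho/v)^N .
\]
We call the points $P=P_\varrho$ of $\operatorname{Spec}R$ the \emph{Chebyshev points}. At $P_\varrho$ we have $u_2=N\varrho$, and $P_1$ is the point $\m$.

\begin{theorem}\label{points}
Let $X$ be a closed oriented four-manifold with $b^+\geq2$. Some power of the ideal of the $N$ Chebyshev points annihilates $D_{X,w}$ for all $w$.
\end{theorem}

\begin{pf}
There are finitely many $w$ modulo $N$, so we may fix $w$. Choose $\alpha\in N\cdot H_2(X;\Z)$ with $r=\alpha^2\geq4$. Blow up $r$ points, and let $\Sigma$ represent $\alpha+e_1+\dots+e_r$. Extend $w$ to a class $w'$ with degrees $k_1,k_2,k_3,0,\dots,0$ on the $e_i$, where $k_1+k_2+k_3=1$. Then $w'\cdot\Sigma\equiv1\pmod N$.

For $h_j\in H_2(X)$ the classes $h_j'=h_j+(h_j\cdot\alpha)e_4$ are orthogonal to $\Sigma$. Let $t=(t_1,0,\dots,0)$, let $\rho\in R$, and let $z$ be a product of loop classes. Theorem \ref{blowup} gives
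\begin{multline}\label{square}
 D_{X',w'}\big(\rho z\,e^{\sum\pi_j(h_j')+t_1\pi_1(\Sigma)}\big)\\
 =D_{X,w}\Big(\rho z\,e^{\sum\pi_j(h_j)+t_1\pi_1(\alpha)}B_{k_1}(t)B_{k_2}(t)B_{k_3}(t)\,B_0(t+h\cdot\alpha)\,B_0(t)^{r-4}\Big).
\end{multline}
By (F1), each Taylor coefficient in $h$ of the left hand side is a matrix coefficient of $\rho\,e^{t_1\pi_1(\Sigma)}$ on $V$. By (\ref{lead}), the factors $B$ on the right can be cancelled. So any $\rho$ that annihilates $V$ annihilates $D_{X,w}$, and the annihilator of $D_{X,w}$ has finite codimension in $R$.

Let $u$ be a zero of this annihilator. We must show that $u$ is a Chebyshev point. Choose $\rho$ so that $D_{X,w}(\rho\,\cdot\,)$ is non-zero and is annihilated by the maximal ideal of $u$. In (\ref{square}) we may then evaluate the $B_n$ at $u$. The left hand side has exponential polynomials in $t_1$ as its coefficients. Comparing $(k_1,k_2)=(n+1,n-1)$ with $(n,n)$, we see that
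\[
 G_n=B_{n+1}B_{n-1}/B_n^2
\]
is a quotient of non-zero exponential polynomials in $t_1$. Put $b_n=\partial_1\log(B_n/B_{n-1})$. Then (\ref{toda}) gives
\[
 G_n'/G_n=b_{n+1}-b_n,\qquad b_n'=G_{n-1}-G_n,\qquad\sum_{n=1}^Nb_n=0,\qquad\prod_{n=1}^NG_n=1 .
\]

Let $t_1\to\infty$ along a generic ray. A non-zero quotient $G$ of exponential polynomials is asymptotic to some $c\,t_1^ke^{\lambda t_1}$, with $G'/G\to\lambda$ and $(G'/G)'\to0$. Each $b_n$ is a linear combination of the $G_i'/G_i$. So $b_n'\to0$, which means that $G_{n-1}-G_n\to0$. As their product is $1$, all the $G_n$ converge to the same $\varrho$, with $\varrho^N=1$. Their exponents $\lambda$ are then zero, and so $b_n\to0$.

The polynomial
\[
 T(x)=\tr\left[\begin{pmatrix}x-b_N&G_{N-1}\\1&0\end{pmatrix}\cdots\begin{pmatrix}x-b_1&G_0\\1&0\end{pmatrix}\right]
\]
is a constant of motion of the periodic Toda lattice \cite{Fl}. Our limit shows that $T=P_\varrho$.

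We compute $T$ again as $t_1\to0$. For $B^\cl$ we have $G_0=0$. By (\ref{hankel}), the matrices then give the recursion of the monic orthogonal polynomials for the functional $f\mapsto[x^{-1}]fe^{t_1x}/P$. The trace is the polynomial of degree $N$, which is $P$. Now $b_n=O(t_1^{-1})$ and $G_n=O(t_1^{-2})$. They differ from their values for $B^\cl$ by $O(t_1^{2N-1})$ and $O(t_1^{2N-2})$. Hence $T=P+O(t_1^N)$, and so $P=T=P_\varrho$.
\end{pf}

\begin{definition}
We say that $X$ has \emph{simple type} in rank $N$ if the ideal of the Chebyshev points itself annihilates $D_{X,w}$ for all $w$.
\end{definition}

For $N=2$ this is the condition $u_2^2=4$ of \cite{KM1}. For $N=3$ it is the condition $u_2^3=27$, $u_3=0$ of \cite{DX}.

Choose $\iota\in R$ congruent to $1$ at $\m$ and to $0$ at the other Chebyshev points, to high order. Put
\[
 \DD_{X,w}(z)=N\,D_{X,w}(\iota z).
\]
On the subalgebra generated by point and surface classes, the automorphism $z\mapsto\omega^{\deg z}z$ multiplies $D_{X,w}$ by $\omega^{d_w}$. It also permutes the Chebyshev points cyclically. So for homogeneous $z$ in this subalgebra, $D_{X,w}(z)$ equals $\DD_{X,w}(z)$ if $\deg z\equiv d_w\pmod{2N}$, and is zero otherwise.

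\subsection{Basic classes}

For $h=(h_1,\dots,h_{N-1})\in H_2(X)^{N-1}$ let $\mu(h)\in\A(X)$ be the linear function of $h$ with $\mu(s\alpha)=\pi(\alpha,t)$. Here $s$ and $t$ are related by (\ref{coords}). In particular $\mu(h_1,0,\dots,0)=c_2/h_1$ is Donaldson's class. We put
\[
 Q(h)=\sum_ll\,h_l^2,\qquad\phi_j(h)=\sum_l\sin\frac{\pi jl}N\;h_l\in H_2(X).
\]

\begin{theorem}[Structure theorem]\label{structure}
Let $X$ be simply connected with $b^+\geq2$, and let $N\geq2$.
\begin{enumerate}
\item There is a finite set of tuples $\mathbf K=(K_1,\dots,K_{N-1})$ of characteristic classes in $H^2(X;\Z)$ such that for all $w$ and all $\rho\in R$
\[
 \DD_{X,w}\big(\rho\,e^{\mu(h)}\big)=e^{Q(h)/2}\sum_{\mathbf K}c_{\mathbf K}(\rho,w,h)\prod_{j=1}^{N-1}\omega^{j(K-K_j)\cdot w}\,e^{K_j\cdot\phi_j(h)},
\]
where $c_{\mathbf K}(\rho,w,h)$ is a polynomial in $h$.
\item Suppose that $\m\rho$ annihilates $\DD_{X,w}$ for all $w$, as it does for $\rho=1$ when $X$ has simple type. Then the $c_{\mathbf K}$ depend neither on $h$ nor on $w$. If $c_{\mathbf K}\neq0$, and $\alpha$ is represented by an immersed sphere with $d$ positive double points, then
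\[
 \alpha^2+|K_j\cdot\alpha|\leq2d\qquad(1\leq j\leq N-1).
\]
\end{enumerate}
\end{theorem}

\begin{pf}
By Theorem \ref{points}, the ring $R$ acts on $\DD_{X,w}$ through a quotient $\bar R$ by a power of $\m$. By Theorem \ref{blowup}, the same $\bar R$ serves for all blow-ups. Let $F_X(w,h)$ be the power series in $h$, with values in the dual module of $\bar R$, given by
\[
 \rho\mapsto\ii^{-(N-1)K\cdot w}\,e^{-Q(h)/2}\,\DD_{X,w}\big(\rho\,e^{\mu(h)}\big).
\]
Since $\prod_j\omega^j=\ii^{N-1}$, we have to expand $F_X$ in the functions
\[
 \chi_{\mathbf K}(w,h)=\exp\sum_jK_j\cdot\Big(\phi_j(h)-\frac{\pi\ii j}Nw\Big).
\]
Theorem \ref{blowup} reads
\begin{equation}\label{Fblow}
 F_{\hat X}(w-ne,\,h+se)=\ii^{-(N-1)n}\,\tilde B_n(s)\,F_X(w,h).
\end{equation}
For an embedded sphere $\sigma$ of square $-p$, and $h$ orthogonal to $\sigma$, Theorem \ref{spheres} reads
\begin{equation}\label{Fsphere}
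 F_X(w+l\sigma,\,h+s\sigma)=\ii^{(N-1)lp}\sum_ie^{p|s|^2/2}\,\theta_{i,l}(s)\,C_i(w,h),
\end{equation}
with $C_i$ independent of $l$ and $s$.

The Gaussian $\exp(-\frac12\sum_\nu|s^{(\nu)}|^2)$ is the product of a function of the mean of the $s^{(\nu)}$ and a function of their differences. The operators $g$ in (\ref{thetail}) do not act on the mean. So $e^{p|s|^2/2}\theta_{i,l}$ is a combination of derivatives of the products $\prod_\nu\tilde B_{k_\nu-l}$, with coefficients in $R$ that do not depend on $l$. Proposition \ref{nodal} describes these products.

For $\alpha\in H_2(X;\Z)$ let $\nabla_{\alpha,j}$ be the derivative in the direction in which $\phi_j(h)$ moves by $\alpha$ and the other $\phi_i(h)$ stay fixed. It acts on $\chi_{\mathbf K}$ by $K_j\cdot\alpha$.

Every $\alpha$ is represented by an immersed sphere, say with $d$ positive double points. As in \cite{FS2}, we blow up all double points and enough further points of the sphere. This gives an embedded sphere in a blow-up $X'$,
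\[
 \sigma=\alpha+\sum_\nu r_\nu e_\nu,\qquad p=\sum_\nu r_\nu^2-\alpha^2>0 .
\]
Here $r_\nu$ is $2$ at a positive double point, $0$ at a negative one, and $1$ otherwise.

(1) Fix $w$, and extend it by zero to $X'$. Call a series \emph{$\alpha$-finite} if it is a finite sum of joint generalised eigenfunctions of the $\nabla_{\alpha,j}$, with integer eigenvalues congruent to $\alpha^2$ modulo $2$. By (\ref{Fsphere}) and Proposition \ref{nodal}, the series
\[
 F_{X'}=F_X\prod_\nu\tilde B_0\big(s^{(\nu)}\big)
\]
is $\sigma$-finite. This property is preserved by differential operators with constant coefficients, and by multiplication with polynomials over $\bar R$. An operator of the first kind projects $\tilde B_0$ onto its term with $\epsilon=(1,\dots,1)$. The polynomial $b_{0,\epsilon}$ is a non-zero constant modulo $\m$, so it is invertible in $\bar R[s]$. Hence $F_X\prod_\nu\exp\sum_j\phi_j(s^{(\nu)})$ is $\sigma$-finite. On this series $\nabla_{\sigma,j}$ acts as $\nabla_{\alpha,j}+\sum r_\nu$. So $F_X$ is $\alpha$-finite.

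Let $\alpha$ run through a basis of $H_2(X;\Z)$. We find that $F_X$ is an exponential polynomial in $h$, and that its exponents $K_j$ are integral and characteristic. There are finitely many $w$ modulo $N$, so one finite set of tuples serves for all.

(2) Evaluate $F_X$ on $\rho$, and let $w$ vary. We may now reduce (\ref{Fblow}) and (\ref{Fsphere}) modulo $\m$. Say that a function of $(w,h)$ has \emph{$\alpha$-weight} $k\in\Z^{N-1}$ if each $\nabla_{\alpha,j}$ multiplies it by $k_j$, and the shift $w\mapsto w+\alpha$ multiplies it by $\omega^{-\sum jk_j}$.

By (\ref{soliton}), the powers of $\ii$ in (\ref{Fsphere}) that depend on $l$ cancel. What remains is a combination of the functions $\exp\sum_jk_j(\phi_j(s)-\pi\ii jl/N)$ with $|k_j|\leq p$. So $F_{X'}$ is a finite sum of functions of $\sigma$-weights $k$ with $|k_j|\leq p$.

By (\ref{Fblow}) and (\ref{soliton}), $F_{X'}$ is the product of $F_X$ with a sum of exponentials. There is one exponential for each choice of signs $\epsilon^{(\nu)}_j$, and its coefficient is non-zero. Its $\sigma$-weight is $\sum_\nu r_\nu\epsilon^{(\nu)}$. Differential operators in the $s^{(\nu)}$ isolate each of these terms, and they preserve $\sigma$-weights. Hence $F_X$ is a finite sum of functions of $\alpha$-weights $k$, with $|k_j+\sum_\nu r_\nu\epsilon_j^{(\nu)}|\leq p$ for all choices of signs. This means that
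\[
 |k_j|\leq p-\sum_\nu r_\nu=2d-\alpha^2 .
\]
The derivatives and shifts for different $\alpha$ commute. A function with $\alpha$-weight $(K_j\cdot\alpha)_j$ for all $\alpha$ in a basis is a constant multiple of $\chi_{\mathbf K}$. This proves the expansion, and the last display is the inequality.
\end{pf}

For $N=2$, formula (\ref{main}) is that of \cite{KM1}. For $N=3$, put $h=(\Gamma,-\ii\Lambda)$. Then $\mu(h)=c_2/\Gamma+c_3/\Lambda$, and (\ref{main}) is the formula of \cite{DIS}. Those papers also prove an adjunction inequality for embedded surfaces of any genus, which we do not obtain.

\section{What is left of the conjecture}

G\"ottsche \cite{G} stated a fully explicit form of the Mari\~no-Moore conjecture for projective surfaces. It concerns the case $h=(h_1,0,\dots,0)$, and its Gaussian factor, its exponents and its roots of unity are exactly those of (\ref{main}). For a simply connected manifold of simple type, the conjecture is thus reduced to the finitely many numerical identities
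\begin{equation}\label{left}
 c_{\mathbf K}=N^{2-\chi_h}\,\beta^{\,c_1^2}\prod_{j=1}^{N-1}SW_X(K_j)\prod_{i<j}\beta_{ij}^{\,K_i\cdot(K_j-K_i)/2},
\end{equation}
up to the sign convention for $SW_X$. Here $\chi_h=\frac12(1+b^+)$, and $c_1^2$ is twice the Euler characteristic plus three times the signature. These identities involve neither $w$ nor $h$.

Our results confirm how (\ref{left}) behaves under blow-up. By (\ref{Fblow}) and (\ref{soliton}), the tuples of $X\#\cp$ are the $(K_j+\epsilon_je)_j$, with coefficients $c_{\mathbf K}\,\beta_\epsilon/\beta$. For manifolds of Seiberg-Witten simple type, the right hand side of (\ref{left}) changes in the same way, by the blow-up formula of \cite{FS3}. So (\ref{left}) holds for such an $X$ if and only if it holds for $X\#\cp$. In particular, the constants $\beta$ and $\beta_{ij}$ arise from instantons alone. We have not proved (\ref{left}) itself, nor that every such $X$ has simple type. The values of the $c_{\mathbf K}$ are what the cobordism program of \cite{Z} would still have to supply.

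\end{document}
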